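\documentclass{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsthm,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{thm}{Theorem}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem*{exm}{Example}

\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\md}{\mathrm{Mod}}
\newcommand{\qcoh}{\mathrm{QCoh}}
\newcommand{\otop}{\mathcal{O}^{\mathrm{top}}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\YY}{\mathfrak{Y}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\GG}{\mathbb{G}}
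\newcommand{\St}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\sep}{\mathrm{sep}}

\begin{document}

\title{Noetherian ring spectra and Deligne--Mumford stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mathew and Meier showed that quasi-coherent sheaves on a derived Deligne--Mumford stack which is affine over the moduli stack of formal groups are modules over its ring of functions. We prove a converse. Every periodic $E_\infty$-ring of finite height with noetherian homotopy groups, and with excellent finite-dimensional $\pi_0$, is the ring of functions on such a stack. Its completed strict local rings are rational, or are algebras over the fixed points of a finite group acting on a Lubin--Tate theory. As applications, we determine the Galois theory of these rings without any regularity assumption, and show that no noetherian $E_\infty$-ring of height two detects more of the stable stems than $\TMF$ does.
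\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a separated Deligne--Mumford stack of finite type over $\Z$. By the theorem of Keel and Mori, $X$ has a coarse moduli space, and \'etale locally on that space it is the quotient of an affine scheme by a finite group. Every function on $X$ comes from the coarse space. Thus the ring $\Gamma(X,\mathcal O_X)$ does not remember the finite groups. For the moduli stack of elliptic curves $M_{ell}$ it is just $\Z[j]$.

In stable homotopy theory, a ring of functions can remember much more. Write $M_{FG}$ for the moduli stack of formal groups.

\begin{thm}[Mathew--Meier \cite{MM}]
Let $X$ be a noetherian separated Deligne--Mumford stack with a flat, quasi-affine map $X\to M_{FG}$, and let $\XX=(X,\otop)$ be an even periodic refinement. Then $\XX$ is $0$-affine: taking global sections gives an equivalence $\qcoh(\XX)\simeq\md(\Gamma(\XX,\otop))$.
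\end{thm}

\begin{exm}
Real $K$-theory $KO$ is the ring of functions on a refinement of $B\Z/2$. The spectrum $\TMF$ of topological modular forms arises in the same way from $M_{ell}$. If $G$ is a finite subgroup of the Morava stabilizer group, the higher real $K$-theory $E_h^{hG}$ arises from $(\spec\pi_0E_h)/G$.
\end{exm}

These ring spectra have complicated torsion in their homotopy groups, and yet their homotopy rings are noetherian. Each was built from a stack known in advance. In this paper we show that there is no other way to obtain such a ring: the stack can be produced from the noetherian hypothesis.

Call an $E_\infty$-ring $R$ \emph{noetherian} if $\pi_*R$ is. Call it \emph{periodic} if, Zariski locally, it has a unit of positive degree. Say that it has \emph{finite height} if each $R_{(p)}$ is $E(n)$-local for some $n$. The first result is local. Here $\St_h$ is the automorphism group of the Honda formal group of height $h$.

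\begin{thm}
Let $R$ be a noetherian, periodic $E_\infty$-ring of finite height. Suppose that $\pi_0R$ is complete local, with separably closed residue field of characteristic $p>0$. Then there are an integer $1\le h\le\dim\pi_0R$, a finite subgroup $G\subset\St_h$, and a map of $E_\infty$-rings
\[ E_h^{hG}\longrightarrow R. \]
For a minimal choice of $G$, the Galois group of $R$ is $G$.
\end{thm}

For the global statement, let $MUP$ be periodic complex bordism. Following Hopkins \cite{Hop}, the comodule algebra $MUP_0R$ defines a stack $X_R$ with an affine map to $M_{FG}$. In general $X_R$ is far from algebraic; for the sphere it is $M_{FG}$ itself.

\begin{mthm}
Let $R$ be a noetherian, periodic $E_\infty$-ring of finite height, such that $\pi_0R$ is excellent and of finite Krull dimension. Then $X_R$ is a noetherian separated Deligne--Mumford stack. It carries a sheaf $\otop$ of noetherian, complex periodic $E_\infty$-rings such that $\XX_R=(X_R,\otop)$ is $0$-affine and $\Gamma(\XX_R,\otop)\simeq R$.
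\end{mthm}

We assume nothing about $MU_*R$, so the sheaf $\otop$ may have odd homotopy. When $MU_*R$ is even and flat over $MU_*$, it is an even periodic refinement in the sense of \cite{MM}. Balderrama, Davies and Linskens \cite{BDL} have refined Hopkins's construction to a spectral stack for the fpqc topology, and have shown that a large class of stacks can be reconstructed from their global sections. What is new here is that a hypothesis on $\pi_*R$ forces the stack to be Deligne--Mumford. In particular, \'etale locally $R$ has a finite Galois extension which is complex periodic, as with $KO\to KU$ or a level structure on $\TMF$.

Our first application is to Galois extensions in the sense of Rognes \cite{Rog}. Mathew and Meier showed that torsors over a $0$-affine stack give Galois extensions of its ring of functions. We prove that there are no others.

\begin{thm}
Every faithful Galois extension of a noetherian, complex periodic $E_\infty$-ring of finite height is \'etale. For $R$ as in the Main Theorem, faithful $G$-Galois extensions of $R$ correspond to $G$-torsors over $X_R$. The same holds for every $0$-affine even periodic refinement of a noetherian stack and its ring of functions.
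\end{thm}

The first assertion was known for Lubin--Tate theories at odd primes by Baker--Richter \cite{BR}, for even periodic rings with regular $\pi_0$ by Mathew \cite[Theorem 6.29]{MatGal}, and for rational rings by Mathew \cite{MatRes}. We use the rational case as input.

The local theorem also limits what a noetherian ring spectrum can detect. Periodicity is not needed for this.

\begin{thm}
Let $R$ be a noetherian $E_\infty$-ring.
\begin{enumerate}
\item If $R$ is $E(n)$-local at a prime $p>n+1$, then $R_{(p)}$ is complex orientable.
\item If $R_{(p)}$ is $E(2)$-local for all $p$, then every element of $\pi_{>0}S^0$ which vanishes in $\TMF$ vanishes in $R$.
\end{enumerate}
\end{thm}

The local theorem is proved as follows. The Lubin--Tate tower, pulled back to $R$, has a monodromy group $G$, and $R$ is an $E_h^{hG}$-algebra. One has to show that $G$ is finite. Two theorems of Burklund, Schlank and Yuan \cite{BSY}, the chromatic Nullstellensatz and the cofreeness of Lubin--Tate rings, give a map from $R$ to a Lubin--Tate theory whose image in even homotopy is fixed by $G$. The noetherian hypothesis makes this image so large that only a finite group can fix it. To globalize, we apply Artin approximation in the homotopy category, and recover the $E_\infty$-structure from Ramzi's theorem on separable algebras \cite{Ram}. Excellence is used only for the approximation. The theorems are false for $E_m$-rings with $m$ finite (Example~\ref{ex:moore}). We make no claim about rings that are only telescopically local.

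Section~\ref{sec:background} collects definitions and the results that we quote. Section~\ref{sec:local} proves the local theorem, and Section~\ref{sec:global} the Main Theorem. Section~\ref{sec:galois} treats Galois theory. Sections~\ref{sec:examples} and~\ref{sec:tmf} contain examples and the results on orientations and on $\TMF$.

We work with $\infty$-categories and write $\otimes$ for the smash product. Derived stacks and their quasi-coherent sheaves are understood as in \cite[\S2]{MM}. An \emph{even complex} is a finite spectrum with cells in even dimensions only.

\section{Noetherian ring spectra}\label{sec:background}

\subsection{Localization and completion}

\begin{definition}
An $E_\infty$-ring $R$ is:
\begin{enumerate}
\item \emph{noetherian} if $\pi_*R$ is a noetherian graded ring;
\item \emph{periodic} if $R_\p$ has a unit of positive degree for every prime $\p\subset\pi_0R$;
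\item \emph{complex periodic} if it is complex orientable and every $R_\p$ has a unit of degree $2$;
\item of \emph{finite height} if for every prime number $p$ there is an $n$ such that $R_{(p)}$ is $E(n)$-local.
\end{enumerate}
We call $R$ \emph{strictly complete} if it satisfies (1), (2) and (4), and $\pi_0R$ is complete local with separably closed residue field.
\end{definition}

If $R$ is noetherian, then $\pi_0R$ is noetherian and each homotopy group of a perfect $R$-module is finitely generated over $\pi_0R$. An $R$-algebra which is \'etale, or perfect as a module, is again noetherian. Since $L_n$ is smashing, finite height passes to all $R$-algebras.

Let $R$ be noetherian, periodic and of finite height, and let $\p\subset\pi_0R$ be prime. Write $R^{sh}_\p$ for the strict henselization, a filtered colimit of \'etale $R$-algebras \cite[\S7.5]{HA}, and $\widehat R_\p$ for its completion \cite[\S7.3]{SAG}. Then $\widehat R_\p$ is strictly complete and
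\[ \pi_*\widehat R_\p\cong\pi_0\widehat R_\p\otimes_{\pi_0R}\pi_*R. \]
These rings are jointly faithfully flat over $R$. In particular, $R$ is complex orientable if every $\widehat R_\p$ is. Indeed, complex orientability is equivalent to the surjectivity of all the maps $R^*(\CP^{j+1})\to R^*(\CP^j)$.

Suppose now that $R$ is strictly complete, with maximal ideal $\m=(x_1,\dots,x_r)\subset\pi_0R$ and residue field $k$. The \emph{Koszul object} is
\[ Q=R/x_1\otimes_R\cdots\otimes_RR/x_r. \]
It is nonzero by Nakayama's lemma. If $M$ is perfect, each homotopy group of $M\otimes_RQ$ has finite length over $\pi_0R$. Let $\Gamma_\m R\to R$ be the colocalization onto the localizing subcategory generated by $Q$. A module $M$ is \emph{complete} if $M\simeq\Hom_R(\Gamma_\m R,M)$. The module $R$ is complete, and is the limit of the objects $R/x_1^a\otimes_R\cdots\otimes_RR/x_r^a$, which lie in the thick subcategory generated by $Q$.

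\subsection{Galois extensions}

Let a finite group $G$ act on an $E_\infty$-$A$-algebra $B$. Recall from \cite{Rog} that $B$ is \emph{$G$-Galois} over $A$ if $A\simeq B^{hG}$ and $B\otimes_AB\simeq\prod_GB$. It is \emph{faithful} if $B\otimes_A-$ is conservative. A Galois extension is dualizable, and faithful Galois extensions are stable under base change \cite[Proposition 6.2.1, Lemma 7.1.1]{Rog}. All of this applies $K(h)$-locally as well.

Conversely, suppose $B$ is dualizable and faithful and $B\otimes_AB\simeq\prod_GB$. Then $B$ is Galois, because $A\to B^{hG}$ becomes an equivalence after tensoring with $B$.

Call an $E_\infty$-ring \emph{connected} if its $\pi_0$ has exactly two idempotents.

\begin{lemma}\label{lem:components}
Let $A\to B$ be a faithful $G$-Galois extension, possibly $K(h)$-local, with $A$ connected. Then $B$ is a finite product of connected rings, which $G$ permutes transitively. If $B'$ is one of them and $H$ is its stabilizer, then $A\to B'$ is a faithful $H$-Galois extension.
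\end{lemma}

\begin{proof}
Taking idempotents commutes with limits of $E_\infty$-rings. So $0$ and $1$ are the only $G$-invariant idempotents of $\pi_0B$. Hence $G$ permutes transitively the atoms of any finite $G$-stable Boolean algebra of idempotents, and there are at most $|G|$ such atoms. This proves the first claim. It follows that $B$ is coinduced from $B'$, which gives the second.
\end{proof}

\subsection{Lubin--Tate theories}

Fix $p$ and $h\ge1$. Let $E=E_h$ be the Lubin--Tate theory of the Honda formal group over $\F_{p^h}$. The group $\GG_h=\St_h\rtimes\mathrm{Gal}(\F_{p^h}/\F_p)$ acts on $E$. For a perfect $\F_{p^h}$-algebra $A$, let $E(A)$ be the Lubin--Tate theory of the base-changed formal group. If $L$ is a perfect field, then
\[ \pi_*E(L)=W(L)[[u_1,\dots,u_{h-1}]][u^{\pm1}], \]
and we write $\m_L$ for the maximal ideal of $\pi_0E(L)$. The group $\St_h$ acts on $E(L)$ compatibly with its action on $E$. The action on $\pi_*E(L)$ is continuous, $W(L)$-linear and faithful.

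\begin{theorem}[Devinatz--Hopkins \cite{DH}; Rognes {\cite[\S5.4]{Rog}}]\label{thm:DH}
There are $K(h)$-local $E_\infty$-rings $E^{hH}$, functorial in the orbit $\GG_h/H$ for closed subgroups $H\subset\GG_h$, with the following properties.
\begin{enumerate}
\item If $H$ is the intersection of a decreasing sequence of open subgroups $H_i$, then $E^{hH}\simeq L_{K(h)}\colim_iE^{hH_i}$. If $H$ is finite, this is the usual homotopy fixed point spectrum.
\item If $U$ is open and normal, then $L_{K(h)}S^0\to E^{hU}$ is a faithful $K(h)$-local $\GG_h/U$-Galois extension.
\end{enumerate}
\end{theorem}

\begin{theorem}[Mathew--Meier {\cite[\S6.2]{MM}}]\label{thm:EO}
For finite $G\subset\GG_h$, the map $E^{hG}\to E$ is a faithful $G$-Galois extension, without $K(h)$-localization.
\end{theorem}

\begin{theorem}[Burklund--Schlank--Yuan {\cite[\S\S3, 5]{BSY}}]\label{thm:BSY}
Let $B$ be a $K(h)$-local $E_\infty$-$E$-algebra.
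\begin{enumerate}
\item There is an $E$-algebra map $B\to E(A)$, with $A$ perfect of Krull dimension zero, which detects nilpotence. In particular, no nonzero compact $K(h)$-local $B$-module becomes zero over $E(A)$.
\item Let $L$ be a perfect field. If two $E$-algebra maps $B\to E(L)$ induce the same map $\pi_0B\to L$, then they induce the same map on $\pi_0$, and hence on all even homotopy groups.
\end{enumerate}
\end{theorem}

Part (2) is the uniqueness half of the cofreeness of $\pi_0E(L)$ as a ring with power operations. That theorem was also announced by Rezk.

\section{The local structure theorem}\label{sec:local}

Until Section~\ref{sec:finitecx}, $R$ is a strictly complete $E_\infty$-ring whose residue field $k$ has characteristic $p>0$.

\subsection{The height of the closed point}

We begin with a form of a standard connectedness principle; compare \cite{Bal}.

\begin{lemma}\label{lem:connected}
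Let $B$ be a complete, connected $E_\infty$-$R$-algebra. Let $X_0,X_1$ be perfect $B$-modules with $X_0\otimes_BX_1=0$. If $X_0\oplus X_1$ generates the same thick subcategory as $B\otimes_RQ$, then $X_0=0$ or $X_1=0$.
\end{lemma}

\begin{proof}
The dual $X_0^\vee$ is a retract of $X_0^\vee\otimes_BX_0\otimes_BX_0^\vee$, so $\Hom_B(X_0,X_1)=0$. Likewise $\Hom_B(X_1,X_0)=0$. The localizing subcategory generated by $B\otimes_RQ$ is therefore the product of those generated by $X_0$ and by $X_1$. The object $B\otimes_R\Gamma_\m R$ splits accordingly as $\Gamma_0\oplus\Gamma_1$. We have $\Hom_B(X_i,\Gamma_i)\simeq X_i^\vee$, so $\Gamma_i\ne0$ if $X_i\neq0$. On the other hand, $\End_B(B\otimes_R\Gamma_\m R)\simeq B$ by completeness, so one of the summands is zero.
\end{proof}

We will use Fitting's lemma in the following form. If an endomorphism $y$ of a perfect module generates a $\pi_0R$-algebra of finite length, then the module splits into a summand on which $y$ is nilpotent and a summand on which $y$ is invertible.

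\begin{proposition}\label{prop:height}
There is an integer $h\ge1$ such that $R$ is $K(h)$-local and $Q$ lies in the thick subcategory generated by $R\otimes V$, where $V$ is a finite complex of type $h$.
\end{proposition}

We call $h$ the \emph{height} of $R$. If $R$ is $E(n)$-local, the proof gives $h\le n$.

\begin{proof}
The ring $R$ is $p$-local, so it is $E(n)$-local for some $n$. On $E(n)$-local spectra, $L_j$ agrees with the finite localization $L_j^f$ \cite[Corollary 6.10]{HoS}. Let $h$ be minimal with $L_hQ\ne0$. Then $1\le h\le n$, since $p$ is nilpotent on $Q$. Choose a finite complex $V$ of type $h$ with a $v_h$-self map $v$ \cite{HS}. As $L^f_{h-1}Q=0$, the module $Q$ lies in the localizing subcategory generated by $Q\otimes V$. By compactness, $Q$ and $Q\otimes V$ generate the same thick subcategory. In particular $Q$ lies in the thick subcategory generated by $R\otimes V$.

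Multiplying a power of $v$ by a unit of $\pi_*R$ gives an endomorphism of $Q\otimes V$ of degree zero. Fitting's lemma gives $Q\otimes V=X_0\oplus X_1$, with $v$ nilpotent on $X_0$ and invertible on $X_1$. Thus
\[ X_1\simeq(Q\otimes V)[v^{-1}]\simeq L_h(Q\otimes V)\neq0,\qquad L_hX_0=0. \]
Since $L_h$ is smashing, $X_0\otimes_RX_1=0$, and Lemma~\ref{lem:connected} gives $X_0=0$. So $Q\otimes V\simeq L_hQ\otimes V$ is $K(h)$-local. The same then holds for the thick subcategory generated by $Q$, and hence for the limit $R$.
\end{proof}

From now on $E=E_h$, where $h$ is the height of $R$.

\begin{proposition}\label{prop:point}
Let $B$ be a $K(h)$-local $E_\infty$-ring which is both an $R$-algebra and an $E$-algebra, with $B\otimes_RQ\ne0$. Then there are an algebraically closed field $L$ and an $E$-algebra map $\xi\colon B\to E(L)$ such that $\xi(\m)$ generates an $\m_L$-primary ideal. The module $E(L)\otimes_RQ$ is nonzero, and its homotopy groups are $\m_L$-power torsion.
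\end{proposition}

\begin{proof}
By Proposition~\ref{prop:height}, $B\otimes_RQ$ is a compact $K(h)$-local $B$-module. Theorem~\ref{thm:BSY}(1) gives $B\to E(A)$ with $E(A)\otimes_RQ\ne0$. This module is torsion for $I=(p,u_1,\dots,u_{h-1})$, so the homotopy of $E(A)/I\otimes_RQ$ is a nonzero $A$-module. The ring $A$ is reduced of dimension zero, so its local rings are fields. Hence this $A$-module remains nonzero after some flat base change $A\to L$ to an algebraically closed field. Let $\xi$ be the composite $B\to E(A)\to E(L)$. Then $E(L)\otimes_RQ\ne0$, so $\xi(\m)\subset\m_L$.

The module $E(L)\otimes_RQ$ lies in the thick subcategory generated by $E(L)\otimes V$, so its homotopy is $\m_L$-power torsion. By Nakayama's lemma, it stays nonzero after localization at any prime of $\pi_0E(L)$ containing $\xi(\m)$. Thus $\m_L$ is the only such prime.
\end{proof}

\subsection{Finiteness of the monodromy}

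\begin{theorem}\label{thm:local}
Let $R$ be strictly complete, of residue characteristic $p$ and height $h$. Then $h\le\dim\pi_0R$. There are a finite subgroup $G\subset\St_h$ and a map of $E_\infty$-rings $E^{hG}\to R$ such that
\[ R^\sep=R\otimes_{E^{hG}}E \]
has local $\pi_0$. The map $R\to R^\sep$ is a faithful $G$-Galois extension.
\end{theorem}

\begin{proof}
\emph{Step 1: the monodromy group.} Choose open normal subgroups $U_1\supset U_2\supset\cdots$ of $\GG_h$ with trivial intersection, and put
\[ R_i=L_{K(h)}(R\otimes E^{hU_i}). \]
This is a faithful $K(h)$-local $\GG_h/U_i$-Galois extension of $R$. It has two further properties, because $E^{hU_i}$ is $K(h)$-locally dualizable. First, $R_i$ is a function spectrum with target $R$, so it is complete. Second, $E^{hU_i}\otimes V$ is a compact $K(h)$-local spectrum, so it lies in the thick subcategory generated by $L_{K(h)}V$ \cite[\S8]{HoS}. Hence $R_i\otimes V$, and therefore $R_i\otimes_RQ$, is a perfect $R$-module.

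Using Lemma~\ref{lem:components}, choose connected factors $B_i$ of $R_i$ such that $R_i\to R_{i+1}\to B_{i+1}$ factors through $B_i$. Let $G_i\subset\GG_h$ be the stabilizer of $B_i$. These are decreasing open subgroups. Put
\[ G=\bigcap_iG_i,\qquad B=L_{K(h)}\colim_iB_i. \]
The maps $E^{hG_i}\to B_i^{h(G_i/U_i)}\simeq R$ are compatible. By Theorem~\ref{thm:DH}, they give a map of $E_\infty$-rings $E^{hG}\to R$. Similarly, $B$ is an $E$-algebra. The group $G$ acts on $B$ by $R$-algebra automorphisms, and $E\to B$ is $G$-equivariant. We will show that $G$ is finite.

\emph{Step 2: the residue field of $B$.} If $M$ lies in the thick subcategory generated by $Q$, then $B\otimes_RM\simeq\colim_iB_i\otimes_RM$, by Proposition~\ref{prop:height}. Therefore
\[ \Lambda=\pi_0\End_B(B\otimes_RQ)\cong\colim_i\pi_0\bigl(B_i\otimes_R\End_R(Q)\bigr) \]
is a filtered colimit of $\pi_0R$-algebras of finite length. They are nonzero, since each $B_i$ is nonzero and complete. So $B\otimes_RQ\ne0$.

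Let $y\in\pi_0B$. Its image in $\Lambda$ generates an algebra of finite length. Fitting's lemma gives an idempotent $\epsilon\in\Lambda$ and a splitting $B\otimes_RQ=X_0\oplus X_1$, with $y$ nilpotent on $X_0$ and invertible on $X_1$. Then $X_0\otimes_BX_1=0$, which is to say that $\epsilon\otimes(1-\epsilon)=0$ on $B\otimes_RQ\otimes_RQ$. The idempotent and this equation are defined over some $B_i$. By Lemma~\ref{lem:connected}, $\epsilon$ is $0$ or $1$. Thus every element of $\pi_0B$ acts on $B\otimes_RQ$ either nilpotently or invertibly.

Choose $\xi\colon B\to E(L)$ as in Proposition~\ref{prop:point}, and let $\mathfrak n$ be the kernel of $\pi_0B\to L$. An element of $\pi_0B$ acts invertibly on $E(L)\otimes_RQ$ exactly when it lies outside $\mathfrak n$. So $\mathfrak n$ is the set of elements acting nilpotently on $B\otimes_RQ$. In particular it is $G$-stable. Each $y\in\pi_0B$ satisfies a monic equation over $\pi_0R$ in $\Lambda$, so the domain $\pi_0B/\mathfrak n$ is algebraic over $k$. As $k$ is separably closed, $\pi_0B/\mathfrak n$ is a purely inseparable extension of $k$, and $G$ acts trivially on it. It contains the residue field $\F_{p^h}$ of $E$, so $G\subset\St_h$.

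\emph{Step 3: invariance.} For $g\in G$, write $g_B$ and $g_L$ for its actions on $B$ and $E(L)$. The composite $g_L^{-1}\circ\xi\circ g_B$ is a map of $E$-algebras. By Step 2, it induces the same map $\pi_0B\to L$ as $\xi$ does. By Theorem~\ref{thm:BSY}(2), we have $\xi\circ g_B=g_L\circ\xi$ on even homotopy groups. Since $g_B$ fixes $R$, we conclude that
\begin{equation}\label{eq:invariant}
\xi(\pi_{2j}R)\subset(\pi_{2j}E(L))^G\qquad\text{for all }j.
\end{equation}

\emph{Step 4: finiteness.} Let $S\subset\pi_0E(L)$ be the image of the map from $W(L)[[T_1,\dots,T_r]]$ sending $T_i$ to $\xi(x_i)$. The $\xi(x_i)$ generate an $\m_L$-primary ideal, so $\pi_0E(L)$ is finite over $S$. By \eqref{eq:invariant}, $G$ fixes $S$ pointwise. A domain which is finite over a subring has only finitely many automorphisms over that subring. So the subgroup $G_0\subset G$ acting trivially on $\pi_0E(L)$ has finite index.

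The group $G_0$ acts on $u$ through a character $\chi\colon G_0\to(\pi_0E(L))^\times$. This character is injective, because $\St_h$ acts faithfully on $\pi_*E(L)$. Choose a unit $\beta\in\pi_{2N}R$ with $N>0$. Applying \eqref{eq:invariant} to $\beta$ gives $\chi^N=1$. Hence $G_0$ is finite, and so is $G$.

\emph{Step 5: conclusion.} The ideal $\m$ is the radical of an ideal with $\dim\pi_0R$ generators. Their images generate an $\m_L$-primary ideal in a local ring of dimension $h$. Krull's height theorem gives $h\le\dim\pi_0R$.

Finally, replace $G$ by a subgroup of minimal order for which a map $E^{hG}\to R$ exists. By Theorem~\ref{thm:EO}, $R^\sep$ is a faithful $G$-Galois extension of $R$. If $H$ is the stabilizer of a connected factor $B'$ of $R^\sep$, we obtain a map $E^{hH}\to(B')^{hH}\simeq R$. So $H=G$ and $R^\sep$ is connected. Since $\pi_0R^\sep$ is finite over the complete local ring $\pi_0R$, it is local.
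\end{proof}

\subsection{Finite complexes}\label{sec:finitecx}

To globalize, we need to describe $R^\sep$ and its complex orientation by a finite amount of data. We first record an elementary bound.

\begin{lemma}\label{lem:jet}
Let $g\in\St_h$ be a nontrivial element of finite order, viewed as a power series. Then $g(x)\not\equiv x$ modulo $x^{2^h+1}$.
\end{lemma}

\begin{proof}
Normalize the valuation on the endomorphism ring of the formal group by $v(p)=1$. As $g$ is a nontrivial root of unity, $v(g-1)\le1/(p-1)$. The leading term of the endomorphism $g-1$ has degree $p^{hv(g-1)}\le p^{h/(p-1)}\le2^h$.
\end{proof}

The next lemma is a weak form of Wood's theorem for higher real $K$-theories. Results of this kind are known, see \cite{Car}, and we include a proof of the form we need.

\begin{lemma}\label{lem:wood}
For finite $G\subset\St_h$, there is an even complex $F$ such that $E$ is a retract of $E^{hG}\otimes F$ as an $E^{hG}$-module.
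\end{lemma}

\begin{proof}
Let $I\subset\pi_0E$ be the maximal ideal and let $m=2^h$. By Lemma~\ref{lem:jet}, $G$ acts faithfully on the $m$-dimensional vector space $\widetilde E_0(\CP^m)/I$. Let $F_0=S^0\oplus(\Sigma^\infty\CP^m)^{\oplus m}$. Let $a_0=(1,w_1,\dots,w_m)\in E_0F_0$, where the $w_i$ form a basis of $\widetilde E_0(\CP^m)$. The translates $ga_0$ are pairwise non-proportional modulo $I$, so their $|G|$-th tensor powers are linearly independent modulo $I$. Put $F=F_0^{\otimes|G|}$ and $a=a_0^{\otimes|G|}$. We can then choose $\phi\in E^0F$ with $\phi(a)\equiv1$ and $\phi(ga)\equiv0$ modulo $I$ for $g\neq1$.

Let $\mathrm{tr}\colon E\to E^{hG}$ be the transfer. The composite of $E^{hG}$-module maps
\[ E\xrightarrow{\ a\ }E\otimes F\xrightarrow{\mathrm{tr}\otimes F}E^{hG}\otimes F\xrightarrow{\ \phi\ }E \]
acts on homotopy by $y\mapsto\sum_g\phi(ga)\,g(y)$. This is the identity on the associated graded of the $I$-adic filtration, so the composite is an equivalence.
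\end{proof}

\begin{proposition}\label{prop:orientable}
Let $A$ be a noetherian $E_\infty$-ring of finite height with a unit of degree $2$. Suppose that $\dim\pi_0A\le d$, and that the unit $S^0\to A$ extends over $\Sigma^{-2}\CP^m$ for $m=2^d$. Then $A$ is complex orientable.
\end{proposition}

\begin{proof}
We may assume that $A$ is strictly complete. If its residue characteristic is zero, it is rational and there is nothing to prove. Otherwise, take $G$ and $A^\sep$ from Theorem~\ref{thm:local}, and note that $h\le d$. The residue field $k'$ of $A^\sep$ is purely inseparable over that of $A$, so $G$ acts trivially on it.

The hypotheses give a class in $A^0(\CP^m)$ which generates
\[ (A^\sep)^0(\CP^m)\cong\pi_0A^\sep\otimes_{\pi_0E}E^0(\CP^m) \]
as a $\pi_0A^\sep$-algebra. This class is $G$-invariant. So $G$ acts trivially on the reduction $k'[x]/x^{m+1}$, where it acts through automorphisms of the Honda formal group. Lemma~\ref{lem:jet} gives $G=1$. Thus $A$ is an $E$-algebra.
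\end{proof}

\section{The associated stack}\label{sec:global}

The goal of this section is the following.

\begin{theorem}\label{thm:main}
Let $R$ be a noetherian, periodic $E_\infty$-ring of finite height, with $\pi_0R$ excellent of Krull dimension $d<\infty$.
\begin{enumerate}
\item The stack $X_R$ is a noetherian separated Deligne--Mumford stack.
\item It underlies a $0$-affine derived stack $\XX_R=(X_R,\otop)$ with $\Gamma(\XX_R,\otop)\simeq R$. The values of $\otop$ on affine \'etale schemes are noetherian and complex periodic, and their formal groups are classified by the map $X_R\to M_{FG}$.
\item If $MUP_1R=0$ and $MUP_0R$ is flat over $MUP_0$, then $X_R\to M_{FG}$ is flat and $\XX_R$ is an even periodic refinement of it.
\end{enumerate}
\end{theorem}

We fix such an $R$ for the rest of the section.

\subsection{Charts}

\begin{definition}
A \emph{chart} for $R$ consists of an \'etale $R$-algebra $R'$ and a faithful Galois extension $R'\to B$ with two properties: $B$ is complex periodic, and $B$ is a retract of $R'\otimes F$ as an $R'$-module for some even complex $F$.
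\end{definition}

\begin{lemma}\label{lem:etale}
Let $R'\to B$ be a faithful $G$-Galois extension such that $B$ is a retract of $R'\otimes F$, for an even complex $F$. For every complex periodic $E_\infty$-$R'$-algebra $A$, the map $A\to A\otimes_{R'}B$ is finite \'etale and faithfully flat.
\end{lemma}

\begin{proof}
The module $A\otimes F$ is a finite sum of even suspensions of $A$, so it is finitely generated and projective. So is its retract $A\otimes_{R'}B$, which is also faithful. By the K\"unneth isomorphism, $\pi_0(A\otimes_{R'}B)$ is a $G$-Galois extension of $\pi_0A$ in the classical sense.
\end{proof}

We quote two more results. The first is Artin approximation, in the generality due to Popescu \cite{Pop}. If a finite system of polynomial equations over an excellent henselian local ring has a solution in the completion, then it has a solution in the ring which is congruent to the given one modulo the maximal ideal. The strict henselizations of $\pi_0R$ are excellent, so this applies to them.

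The second is due to Ramzi \cite[\S3]{Ram}. An algebra is \emph{separable} if its multiplication has a bimodule section. For an $E_\infty$-ring $A$, the forgetful functor from separable $E_\infty$-$A$-algebras to separable commutative algebras in the homotopy category of $\md(A)$ is an equivalence.

\begin{proposition}\label{prop:charts}
Every prime $\p\subset\pi_0R$ lies in the image of $\spec\pi_0R'$ for some chart $R\to R'\to B$.
\end{proposition}

\begin{proof}
Put $m=2^d$. Given a finite group $G$, an even complex $F$ and a flat $E_\infty$-$R$-algebra $A$, consider the following data in the homotopy category of $A$-modules.
\begin{enumerate}
\item[(a)] An idempotent endomorphism $\epsilon$ of $A\otimes F$, with image $B$.
\item[(b)] A commutative algebra structure on $B$, with an action of $G$ by algebra maps.
\item[(c)] An inverse to the resulting map $B\otimes_AB\to\prod_GB$.
\item[(d)] A unit in $\pi_2B$, together with its inverse.
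\item[(e)] An extension of the unit of $B$ over $\Sigma^{-2}\CP^m$.
\end{enumerate}
These data amount to finitely many elements of modules
\[ \pi_j(A\otimes Y)\cong\pi_0A\otimes_{\pi_0R}\pi_j(R\otimes Y), \]
for finite spectra $Y$, subject to finitely many identities formed from composition and tensor product. Choose finite presentations of the $\pi_0R$-modules $\pi_j(R\otimes Y)$ that occur. The data are then described by solutions in $\pi_0A$ of one finite system of polynomial equations over $\pi_0R$.

For suitable $G$ and $F$, there is a solution over $\widehat R_\p$ with $B$ faithful. In positive residue characteristic, take $B=(\widehat R_\p)^\sep$, and use Theorem~\ref{thm:local} and Lemma~\ref{lem:wood}. In residue characteristic zero, choose a unit $\beta\in\pi_{2N}\widehat R_\p$ with $N>0$. Take $F=\bigoplus_{0\le j<N}S^{2j}$, and let $B$ be the free module $\widehat R_\p\otimes F$ with homotopy ring
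\[ \pi_*\widehat R_\p[u]/(u^N-\beta),\qquad |u|=2. \]
The group $G$ of $N$-th roots of unity acts by scaling $u$, and (c) holds because $N$ is invertible. Datum (e) exists because $B$ is rational.

By Artin approximation, there is a solution over $R^{sh}_\p$ congruent to this one. Congruent idempotents in the finite algebra $\pi_0\End(\widehat R_\p\otimes F)$ are conjugate. So the new module $B$ becomes equivalent to the old one over $\widehat R_\p$, and it is therefore faithful over $R^{sh}_\p$. A faithful perfect module is a compact generator, so $R^{sh}_\p$ lies in the thick subcategory generated by $B$. This fact and the solution both descend to some \'etale $R$-algebra $R'$ through which $R\to R^{sh}_\p$ factors.

We now have a faithful perfect $R'$-module $B$ with the data (a)--(e). By (c), it is a separable commutative algebra in the homotopy category. Ramzi's theorem makes it an $E_\infty$-$R'$-algebra with an action of $G$. By (c) again, it is a faithful $G$-Galois extension. It is noetherian of finite height, and $\dim\pi_0B\le d$. By (d), (e) and Proposition~\ref{prop:orientable}, it is complex periodic.
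\end{proof}

\subsection{Gluing}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:charts} and quasi-compactness, there are finitely many charts $R\to R'_i\to B_i$ such that $\prod_iR'_i$ is faithfully flat over $R$. Put $B=\prod_iB_i$, and let $B^\bullet=B^{\otimes_R(\bullet+1)}$ be the cobar construction. Lemma~\ref{lem:etale} shows that
\begin{equation}\label{eq:cover}
A\to A\otimes_RB\ \text{ is \'etale and faithfully flat for every complex periodic $R$-algebra $A$.}
\end{equation}

Taking $A=B$, we see that $\spec\pi_0B^\bullet$ is an \'etale groupoid of noetherian affine schemes. Let $X$ be its quotient, a noetherian Deligne--Mumford stack. The ring $\pi_0(B_i\otimes_RB_j)$ is finite over $\pi_0R'_i\otimes_{\pi_0R}\pi_0R'_j$, and hence over $\pi_0B_i\otimes_\Z\pi_0B_j$. So the diagonal of $X$ is finite and $X$ is separated.

The formal groups of the complex periodic rings $B^\bullet$ define a map $X\to M_{FG}$. As for any complex periodic ring, we have
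\[ \spec\pi_0(MUP\otimes B^\bullet)\cong\spec\pi_0B^\bullet\times_{M_{FG}}\spec MUP_0. \]
By \eqref{eq:cover} for $A=MUP\otimes R$, the left side is the \v{C}ech nerve of an \'etale cover of $\spec MUP_0R$. Hence
\[ X\times_{M_{FG}}\spec MUP_0\cong\spec MUP_0R. \]
The same argument for the tensor powers of $MUP$ identifies the descent data. Thus $X\cong X_R$, which proves (1).

Given an \'etale map $\spec T\to X$, pull it back to get a cosimplicial \'etale $\pi_0B^\bullet$-algebra. By the topological invariance of the \'etale site \cite[\S2.4]{MM}, this lifts functorially to an \'etale $B^\bullet$-algebra $\widetilde T^\bullet$. Define
\[ \otop(\spec T)=\Tot\widetilde T^\bullet. \]
By faithfully flat descent, the spectral sequence of this totalization is concentrated on the zero line. So $\pi_j\otop$ is the coherent sheaf on $X$ whose pullback to the atlas is $\pi_jB$. In particular $(X,\otop)$ is a derived stack. The rings $\otop(\spec T)$ are noetherian and complex periodic, since this can be checked on a faithfully flat \'etale cover. The sheaf does not depend on the charts, since any two families of charts are contained in their union.

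By \cite[\S2.3]{MM}, we have $\qcoh(\XX_R)\simeq\Tot\md(B^\bullet)$. Faithfully flat \'etale maps and faithful Galois extensions are descendable, and descendable maps are closed under composition \cite[\S3]{MatGal}. So $R\to B$ is descendable, and $\md(R)\to\Tot\md(B^\bullet)$ is a symmetric monoidal equivalence. This proves (2).

Finally, the pullback of $\pi_j\otop$ to $\spec MUP_0R$ is the module $MUP_jR$. So evenness and flatness can be read off from $MUP_*R$, which gives (3).
\end{proof}

\section{Applications to Galois theory}\label{sec:galois}

We use the following theorem of Mathew \cite[Theorem 1.5]{MatRes}: every faithful Galois extension of a rational noetherian $E_\infty$-ring with a unit of degree $2$ is \'etale. Cofreeness lets us transport this from characteristic zero to every height.

\begin{theorem}\label{thm:algebraic}
Let $A$ be a noetherian, complex periodic $E_\infty$-ring of finite height. Then every faithful Galois extension of $A$ is \'etale.
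\end{theorem}

\begin{proof}
By faithfully flat descent, it is enough to show that the extension splits over each $\widehat A_\p$. So we may assume that $A$ is strictly complete. By Lemma~\ref{lem:components}, we must show that a connected faithful $H$-Galois extension $A\to B$ has $H=1$. In residue characteristic zero, this is Mathew's theorem.

Suppose the residue characteristic is $p>0$. By Lemmas~\ref{lem:wood} and~\ref{lem:etale}, the extension $A\to A^\sep$ of Theorem~\ref{thm:local} is \'etale. It is local, so it is trivial. Thus $A$ is an $E$-algebra, and $H$ acts on $B$ by $E$-algebra maps.

As $B$ is a nonzero perfect $A$-module, it is $K(h)$-local and $B\otimes_AQ\ne0$. Choose $\xi\colon B\to E(L)$ as in Proposition~\ref{prop:point}. The ring $\pi_0B$ is finite over $\pi_0A$ and connected, so it is local. The kernel of $\pi_0B\to L$ lies over $\m$, so it is the maximal ideal. The residue field of $B$ is purely inseparable over that of $A$, so $H$ acts trivially on it. By Theorem~\ref{thm:BSY}(2), we have $\xi\circ g=\xi$ on $\pi_0B$ for all $g\in H$.

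It follows that $H$ fixes the point of $\spec\pi_0(B\otimes\Q)$ with values in the fraction field of $\pi_0E(L)$ given by $\xi$. By Mathew's theorem, $\spec\pi_0(B\otimes\Q)$ is an $H$-torsor over $\spec\pi_0(A\otimes\Q)$. So $H$ acts freely on its points, and $H=1$.
\end{proof}

\begin{corollary}
In Theorem~\ref{thm:local}, the ring $R^\sep$ has no nontrivial connected faithful Galois extensions. Hence $G$ is the Galois group of $R$ in the sense of \cite{MatGal}.
\end{corollary}

\begin{proof}
The ring $R^\sep$ is strictly complete and complex periodic, so Theorem~\ref{thm:algebraic} applies. It is a connected $G$-Galois extension of $R$, and hence the universal cover.
\end{proof}

We can now prove the converse to \cite[Theorem 5.8]{MM}.

\begin{theorem}\label{thm:galoisstack}
Let $\YY=(Y,\otop)$ be a $0$-affine derived stack. Suppose that the values of $\otop$ on affine \'etale schemes are noetherian, complex periodic and of finite height. For every finite group $G$, the groupoid of $G$-torsors over $Y$ is equivalent to that of faithful $G$-Galois extensions of $\Gamma(\YY,\otop)$.
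\end{theorem}

This applies to the stacks $\XX_R$. It also applies to every $0$-affine even periodic refinement of a noetherian stack, where finite height is automatic \cite[\S4.2]{MM}.

\begin{proof}
A faithful $G$-Galois extension is the same as a dualizable, faithful commutative algebra $B$ with $G$-action such that $B\otimes B\simeq\prod_GB$. Consider the symmetric monoidal equivalence
\[ \md(\Gamma(\YY,\otop))\simeq\lim_U\md(\otop(U)), \]
where $U$ runs over the affine \'etale schemes over $Y$. Dualizability and the condition on $B\otimes B$ can be checked on each $U$. An object which is faithful on each $U$ is faithful, and faithful Galois extensions are stable under base change. So a faithful $G$-Galois extension of $\Gamma(\YY,\otop)$ is a compatible family of such extensions of the rings $\otop(U)$. By Theorem~\ref{thm:algebraic} and the topological invariance of the \'etale site, this is a compatible family of $G$-torsors over the schemes $U$.
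\end{proof}

\section{Some examples}\label{sec:examples}

\subsection{Singular rings}

\begin{example}
Let $K$ be a connected finite complex. The ring $KU^K$ is noetherian, complex periodic and of finite height, though usually neither even nor reduced. Its $\pi_0$ is a nilpotent thickening of $\Z$. By Theorem~\ref{thm:algebraic}, its Galois group is trivial, whatever $\pi_1K$ may be.
\end{example}

\begin{example}
Let $H$ be a finite group. The $H$-fixed points of equivariant complex $K$-theory form an even periodic $E_\infty$-$KU$-algebra. Its $\pi_0$ is the representation ring $R(H)$, which is singular in general. Its Galois group is the \'etale fundamental group of $\spec R(H)$.
\end{example}

\subsection{Rings which are not periodic}

Away from characteristic zero, periodicity is automatic locally.

\begin{proposition}\label{prop:family}
Let $R$ be a $p$-local, $E(n)$-local, noetherian $E_\infty$-ring. There is a family of $E_\infty$-$R$-algebras whose homotopy rings are jointly faithfully flat over $\pi_*R$, such that each member is either rational or an algebra over some $E_h^{hG}$, with $1\le h\le n$ and $G\subset\St_h$ finite.
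\end{proposition}

\begin{proof}
Consider the localizations $R_{\mathfrak P}$ at the homogeneous primes $\mathfrak P\subset\pi_*R$. If $p\notin\mathfrak P$, then $R_{\mathfrak P}$ is rational. Suppose $p\in\mathfrak P$. Form the Koszul object of $R_{\mathfrak P}$ on finitely many even elements which generate $\mathfrak P$ up to radical. It is nonzero and $E(n)$-local, and its homotopy is a graded module of finite length.

If $R_{\mathfrak P}$ had no unit of nonzero degree, this Koszul object would have only finitely many nonzero homotopy groups, all $p$-power torsion. It would then be $E(n)$-acyclic, a contradiction. So $R_{\mathfrak P}$ is periodic. Now apply Theorem~\ref{thm:local} to the completion of its strict henselization.
\end{proof}

\begin{corollary}\label{cor:large}
For $R$ as in Proposition~\ref{prop:family}, the following hold.
\begin{enumerate}
\item If $p>n+1$, then $R$ is complex orientable.
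\item If $\alpha\in\pi_{>0}S^0$ vanishes in $E_h^{hG}$ for all $1\le h\le n$ and all finite $p$-subgroups $G\subset\St_h$, then $\alpha$ vanishes in $R$.
\end{enumerate}
\end{corollary}

\begin{proof}
Both conclusions can be checked on the family of Proposition~\ref{prop:family}, and both are clear for its rational members. The group $\St_h$ has an element of order $p$ only if $p-1$ divides $h$. So in (1), each $E_h^{hG}$ has even homotopy and is complex orientable. For (2), note that restriction to a Sylow $p$-subgroup of $G$ is injective on $\pi_*E_h^{hG}$, by the transfer.
\end{proof}

\subsection{A non-example}

\begin{example}\label{ex:moore}
Let $p$ be odd and $m\ge2$. By Burklund \cite{Bur}, the Moore spectrum $S^0/p^{m+1}$ is an $E_m$-ring. Its $E(1)$-localization has finite homotopy groups and a unit of positive degree, so it is noetherian and periodic. But $\alpha_1$ is nonzero in it. It is therefore not complex orientable, and not an algebra over $E_1^{hG}$ for any finite $G$. So no finite amount of commutativity suffices for Theorem~\ref{thm:local}.
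\end{example}

\section{Applications to topological modular forms}\label{sec:tmf}

The ring $\TMF$ satisfies the hypotheses of the Main Theorem. The map $M_{ell}\to M_{FG}$ is affine \cite[\S7]{MM}, so the stack $X_\TMF$ is $M_{ell}$. At a supersingular point, the group $G$ of Theorem~\ref{thm:local} is the automorphism group of the elliptic curve. These groups are large enough to account for all the $p$-torsion in $\St_2$, and this gives $\TMF$ an extremal property.

\begin{theorem}
Let $R$ be a noetherian $E_\infty$-ring such that $R_{(p)}$ is $E(2)$-local for every $p$. If $\alpha\in\pi_{>0}S^0$ vanishes in $\pi_*\TMF$, then it vanishes in $\pi_*R$.
\end{theorem}

\begin{proof}
We may assume that $\alpha$ is $p$-primary and that $R$ is $p$-local. By Corollary~\ref{cor:large}(2), it suffices to show that $\alpha$ vanishes in $E_h^{hG}$ for $h\le2$ and $G\subset\St_h$ a finite $p$-group. Since $\pi_*E_h$ is torsion-free, we may assume $G\ne1$.

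If $h=1$, then $p=2$ and $E_1^{hG}$ is the $2$-completion of $KO$. The Tate curve gives a ring map $\TMF\to KO((q))$ \cite{HL}, and $\pi_*KO\to\pi_*KO((q))$ is injective. So $\alpha$ vanishes in $KO$.

If $h=2$, then either $p=3$ and $G$ has order $3$, or $p=2$ and $G$ is isomorphic to a subgroup of the quaternion group of order $8$ \cite{Hew}. In both cases the automorphism group of the supersingular elliptic curve over $\overline{\F}_p$ contains a copy of $G$. By the Skolem--Noether theorem, the two copies are conjugate in the division algebra, and hence in $\GG_2$. The universal deformation of the curve therefore gives a ring map $\TMF\to E_2(\overline{\F}_p)^{hG}$. The map $E_2^{hG}\to E_2(\overline{\F}_p)^{hG}$ is a completed extension of scalars along $W(\F_{p^2})\to W(\overline{\F}_p)$, so it is injective on homotopy. Hence $\alpha$ vanishes in $E_2^{hG}$.
\end{proof}

\end{document}
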